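\documentclass{amsart}
\usepackage{amssymb,hyperref,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\title{Planar graphs have isometric-universal graphs with $2^{n^{1/3+o(1)}}$ vertices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A graph is isometric-universal for a class if it contains a distance-preserving copy of every member of the class. Such a graph provides distance labels, but it is a more rigid object, because the distances between all labels of all members must form a single metric. For $n$-vertex planar graphs, the least number of vertices was known to lie between $2^{\Omega(n^{1/3})}$ and $2^{\widetilde O(\sqrt n)}$.

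In this paper, we introduce {\em records}, which are compressed descriptions of the distances from a vertex to a path. Records can be compared locally, and no sequence of comparisons produces a shortcut, even when the records come from different graphs. We use them to build an isometric-universal graph for $n$-vertex planar graphs with $2^{n^{1/3+o(1)}}$ vertices. The exponent $1/3$ is optimal. Up to a subpolynomial factor in the label length, this strengthens the recent distance labeling theorem of Alstrup and Jensen.
\end{abstract}

\maketitle

\section{Introduction}

Universal graphs appear both in combinatorics and in the theory of data structures. In combinatorics, they measure how efficiently the members of a class can overlap inside one host. In the theory of data structures, a vertex of the host serves as a label, and a small host means that a few bits at each vertex are enough to answer queries.

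For adjacency the two points of view are equivalent. Kannan, Naor, and Rudich observed that adjacency labels of $k$ bits amount to a graph on about $2^k$ vertices containing each member of the class as an induced subgraph \cite{KNR}. Planar graphs on $n$ vertices have such a host with $n^{1+o(1)}$ vertices \cite{DEGJMM}.

For distances only one implication is available. An {\em isometric-universal graph} contains a distance-preserving copy of each member, so its vertices can be used as distance labels. In the other direction, we may glue all members together along equal labels. A path in the resulting graph can leave one member, travel through many others, and return early. A labeling scheme says nothing about such a path. The basic problem is therefore {\bf how small a host can be when shortcuts are forbidden}.

Esperet, Gavoille, and Groenland studied this problem in response to a question of Winkler \cite{EGG}. They found a host with $3^{n+O(\log^2 n)}$ vertices for all $n$-vertex graphs, and they used separators to obtain $2^{\widetilde O(\sqrt n)}$ vertices for planar graphs. (The notation $\widetilde O$ hides polylogarithmic factors.) To our knowledge, the planar exponent $1/2$ has not been improved since. The lower bound $2^{\Omega(n^{1/3})}$ follows from work of Gavoille, Peleg, P\'erennes, and Raz on distance labels \cite{GPPR}.

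Planar distance labels had the same gap for many years \cite{GPPR,GU}. Rotbart and Weimann recently closed it, up to logarithmic factors, for the vertices of one face \cite{RW}. Alstrup and Jensen then obtained labels of $\widetilde O(n^{1/3})$ bits for all vertices \cite{AJ}; see also \cite{PDR}. For the reason just given, a bound on labels does not bound the size of an isometric-universal graph. We prove that the exponent is nevertheless the same.

\begin{maintheorem}
Let $u(n)$ be the least number of vertices in a graph that contains every $n$-vertex planar graph isometrically. Then
\[
\Omega(n^{1/3})\le \log u(n)\le n^{1/3}\,2^{O(\sqrt{\log n})}.
\]
In particular $u(n)=2^{n^{1/3+o(1)}}$.
\end{maintheorem}

This is Theorem \ref{thm:main}, and the upper bound is the new part. It determines the exponent, though a subpolynomial factor still separates the two bounds on $\log u(n)$. The construction gives a smaller host when the diameter is small.

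\begin{maintheorem}
For $\Delta\ge1$, the connected planar graphs with at most $n$ vertices and diameter at most $\Delta$ have an isometric-universal graph $U$ with $\log|V(U)|\le \sqrt{\Delta}\,2^{O(\sqrt{\log n})}$.
\end{maintheorem}

We now outline the argument and indicate which parts come from earlier work. Section \ref{sec:background} cuts a planar graph along short geodesic paths and encodes the distances to each path as {\em walks} with steps $\pm1$. This material is a variant of the reduction in \cite{AJ}. Its key fact, that the steps of two such walks change order at most twice, goes back to Li and Parter \cite{LP}.

Alstrup and Jensen compress walks by alternating two operations: cutting at a position, and splitting by comparison with a pivot walk. We use both. They send the walks that are incomparable with the pivot to a separate instance. In a universal graph this creates a difficulty, since a path may leave that instance and reenter it carrying data from another graph. Section \ref{sec:strips} supplies our remedy, which is to keep an {\em upper} and a {\em lower transform} of each such walk in all the other instances.

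Sections \ref{sec:records} and \ref{sec:short} are the core of the paper. The first defines records and proves that they admit no shortcuts. The second proves that all records can be made short simultaneously. Its weighting argument is in the spirit of spanning trees with low crossing number and partition trees \cite{CW,Chan}. Section \ref{sec:main} assembles the host, using the idea from \cite{EGG} of examining the highest separator that a path meets. We close with two conjectures.

\section{Planar graphs and walks}\label{sec:background}

This section fixes terminology and collects the facts about planar graphs that we use. Graphs are finite, simple, undirected, and unweighted. Logarithms written $\log$ have base $2$, and $[0,\ell]$ denotes $\{0,1,\dots,\ell\}$.

\subsection{Isometric-universal graphs}

\begin{definition}
A map $\phi:V(G)\to V(U)$ is an {\it isometric embedding} if $d_U(\phi(u),\phi(v))=d_G(u,v)$ for all $u,v$. The graph $U$ is {\it isometric-universal} for a class if every member has an isometric embedding in $U$.
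\end{definition}

A {\it distance labeling scheme} for a class assigns binary strings to the vertices of each member, in such a way that one fixed function of two strings returns the distance between the vertices. We need the following lower bound.

\begin{theorem}[\cite{GPPR}]\label{thm:lower}
Every distance labeling scheme for unweighted $n$-vertex planar graphs uses a label of $\Omega(n^{1/3})$ bits.
\end{theorem}

\subsection{Walks}

\begin{definition}
A {\it walk of length $\ell$} is a function $f:[0,\ell]\to\mathbb Z$ whose {\it steps} $f(t)-f(t-1)$ all equal $\pm1$. It is {\it monotone} if all its steps are equal. Let $f$ and $g$ be walks of length $\ell$.
\begin{itemize}
\item Their {\it pairing} is $\pair fg=\min_t\,(f(t)+g(t))$.
\item We write $f\preceq g$ if each step of $f$ is at most the corresponding step of $g$. Equivalently, $g-f$ is nondecreasing. We write $f\prec g$ if in addition $g-f$ is not constant.
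\item The number $\sigma(f,g)$ counts the sign changes in the sequence of nonzero increments of $f-g$.
\end{itemize}
\end{definition}

Thus $f$ and $g$ are comparable exactly when $\sigma(f,g)=0$. For $r\ge1$, we have $\sigma(f,g)\ge r$ exactly when there are $r+2$ points along which $f-g$ goes strictly up and down in alternation. If we cut $[0,\ell]$ into consecutive intervals, then the values of $\sigma$ on the pieces sum to at most $\sigma(f,g)$.

\subsection{Walks coming from planar graphs}\label{sub:planar}

Let $H$ be a connected bipartite plane graph with at most $N$ vertices, and fix a breadth-first search tree. A {\it root path} is a tree path starting at the root, and a {\it vertical path} is a subpath of a root path. Vertical paths are shortest paths in $H$.

Given an integer $\tau\ge2$, some residue class of depths modulo $\tau$ contains at most $N/\tau$ vertices. Choose a class with the fewest vertices, and call its vertices {\it marked}. The next lemma organizes the others.

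\begin{lemma}\label{lem:regions}
There is a family of connected induced subgraphs of $H$, called regions, with the following properties.
\begin{itemize}
\item The regions of level $1$ are the components left after deleting the marked vertices.
\item Each region $\Gamma$ contains a nonempty vertical path $P(\Gamma)$ of length less than $\tau$.
\item The regions of level $i+1$ are the components of $\Gamma-P(\Gamma)$, where $\Gamma$ runs over the regions of level $i$.
\item There are $O(\log N)$ levels.
\end{itemize}
\end{lemma}

\begin{proof}
We always take $P(\Gamma)$ to be the intersection of $\Gamma$ with a root path. We first check that every root path meets every region in a vertical path or not at all. At level $1$ this holds because a region lies between two consecutive marked depths. That also gives the length bound.

Now let $v,v'$ lie in one component of $\Gamma-P(\Gamma)$, with $v$ an ancestor of $v'$. By induction, the tree path between them lies in $\Gamma$. If it met $P(\Gamma)$, then the root path defining $P(\Gamma)$ would contain $v$, which is false. So this tree path lies in the same component.

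The fundamental cycle argument of Lipton and Tarjan \cite[proof of Lemma 2]{LT} shows that, for any rooted spanning tree of a planar graph and any nonnegative vertex weights, there are two root paths whose deletion leaves components of at most $2/3$ of the total weight. Apply this with weight $1$ on $\Gamma$ and weight $0$ elsewhere. Delete the first path from $\Gamma$, and then delete the second from the resulting regions, skipping empty intersections. Within two levels the size of the regions drops by a factor of $2/3$. Repeating this gives the last property.
\end{proof}

Fix a region $\Gamma$ and write $P(\Gamma)=v_0v_1\cdots v_\ell$ in order of increasing depth. This path has no chords. Each other edge of $\Gamma$ that meets it does so on the left or on the right. We count the edges at $v_0$ and $v_\ell$ as left edges. For a side $\epsilon\in\{L,R\}$, obtain $\Gamma^\epsilon$ from $\Gamma$ by deleting the edges on the opposite side.

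\begin{definition}\label{def:graphwalks}
Let $v\in\Gamma$.
\begin{itemize}
\item Let $\rho(v)$ be the element of $[0,\ell]$ nearest to $\operatorname{depth}(v)-\operatorname{depth}(v_0)$. The {\it projected walk} of $v$ is $\widetilde f_v(t)=|t-\rho(v)|$.
\item The {\it side walk} of $v$ on side $\epsilon$ is $f_v^\epsilon(t)=d_{\Gamma^\epsilon}(v,v_t)$ if $v$ is connected to $P(\Gamma)$ in $\Gamma^\epsilon$. Otherwise it is $\widetilde f_v+N$.
\end{itemize}
\end{definition}

These functions are walks because $H$ is bipartite. Part (4) below is the observation of \cite{LP}, in essentially the form of \cite[Lemma 2.4]{AJ}. We include its proof.

\begin{lemma}\label{lem:graphwalks}
Let $u,v\in\Gamma$ and $\epsilon,\epsilon'\in\{L,R\}$.
\begin{enumerate}
\item We have $\pair{f_u^\epsilon}{f_v^{\epsilon'}}\ge d_H(u,v)$.
\item If $v\in P(\Gamma)$, then $f_v^L=f_v^R=\widetilde f_v$ and $\pair{\widetilde f_v}{\widetilde f_v}=0$.
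\item If $uv$ is an edge of $\Gamma$, then $|\widetilde f_u-\widetilde f_v|\le1$ everywhere. If it is an edge of $\Gamma^\epsilon$, then also $|f_u^\epsilon-f_v^\epsilon|\le1$ everywhere.
\item We have $\sigma(f_u^\epsilon,f_v^\epsilon)\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $f_v^\epsilon(t)\ge d_H(v,v_t)$. Part (2) holds because $P(\Gamma)$ is a shortest path. Part (3) holds because depths and distances change by at most one along an edge.

For part (4), we may assume that $u$ and $v$ are connected to $P(\Gamma)$ in $\Gamma^\epsilon$, since $\widetilde f_v+N$ has the same steps as the side walk of $v_{\rho(v)}$. Put $\delta(z)=d_{\Gamma^\epsilon}(u,z)-d_{\Gamma^\epsilon}(v,z)$ and suppose there are three sign changes. After possibly exchanging $u$ and $v$, five vertices in order along the path have values $\delta_0<\delta_1>\delta_2<\delta_3>\delta_4$. Set $c=\min(\delta_1,\delta_3)$. Then $\delta_2<c$ and $\min(\delta_0,\delta_4)<c$. So four of these vertices alternate between $\{\delta<c\}$ and $\{\delta\ge c\}$.

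The function $\delta$ does not increase along a shortest path toward $u$, and it does not decrease along a shortest path toward $v$. Hence the two low vertices are joined within $\{\delta<c\}$, and the two high vertices are joined within $\{\delta\ge c\}$. But all four lie, in alternating order, on the boundary of a thin disk along the empty side of $P(\Gamma)$. Two disjoint paths outside that disk cannot join them in this way.
\end{proof}

\section{Strips}\label{sec:strips}

In this section, we divide the walks of a given length according to a chain of pivots. We define three transforms for each resulting strip and then study their effect on $\sigma$.

\subsection{Three transforms}

\begin{definition}
A {\it chain} of length $\ell\ge1$ is a sequence $p_0\prec p_1\prec\dots\prec p_m$ of walks of length $\ell$, where $p_0$ is decreasing and $p_m$ is increasing. The walks $p_1,\dots,p_{m-1}$ are its {\it pivots}. Let $1\le j\le m$.
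\begin{itemize}
\item The {\it $j$th strip} consists of the walks $f$ with $p_{j-1}\preceq f\preceq p_j$.
\item A step is {\it free} for this strip if $p_{j-1}$ and $p_j$ take different steps there. Let $\pi_j(t)$ count the free steps among the first $t$ steps, and put $\ell_j=\pi_j(\ell)$.
\item Let $q_j:[0,\ell]\to\mathbb Z$ start at $0$, stay constant across free steps, and take the common step of $p_{j-1}$ and $p_j$ elsewhere.
\end{itemize}
A walk is {\it settled} if it is comparable with every pivot, or equivalently if it lies in some strip. Otherwise it is {\it unsettled}.
\end{definition}

Each step is free for exactly one strip, so $\ell_1+\dots+\ell_m=\ell$.

\begin{definition}
The {\it upper}, {\it lower}, and {\it dual transforms} of a walk $f$ are the following functions of $k\in[0,\ell_j]$:
\begin{align*}
f_j^\up(k)&=\max_t\,\bigl(f(t)-q_j(t)-|k-\pi_j(t)|\bigr),\\
f_j^\dn(k)&=\min_t\,\bigl(f(t)-q_j(t)+|k-\pi_j(t)|\bigr),\\
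f_j^*(k)&=\min_t\,\bigl(f(t)+q_j(t)+|k-\pi_j(t)|\bigr).
\end{align*}
\end{definition}

The upper and lower transforms bound the pairing from opposite sides, and they agree on the strip itself.

\begin{lemma}\label{lem:transforms}
Let $f$ and $g$ be walks of length $\ell$.
\begin{enumerate}
\item Each transform of $f$ is a walk of length $\ell_j$. Applying the same transform to $f$ and $g$ does not increase $\max(f-g)$.
\item We have $\pair{f_j^\dn}{g_j^*}\le\pair fg\le\pair{f_j^\up}{g_j^*}$.
\item If $f$ lies in the $j$th strip, then $f_j^\up=f_j^\dn$.
\item If $f\succeq p_j$ or $f\preceq p_{j-1}$, then $f_j^\up$ and $f_j^\dn$ are monotone.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the subscript $j$ on $q$, $\pi$, and the transforms.

(1) Each expression being optimized changes by $1$ when $k$ does, and it is congruent to $f(0)+k$ modulo $2$. So the transforms are walks. Each transform preserves pointwise inequalities and commutes with adding constants, which gives the second claim.

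(2) For every $t$ we have $f^\dn(\pi(t))+g^*(\pi(t))\le f(t)+g(t)$. This is the first inequality. Given $k$, choose $t$ attaining $g^*(k)$. Using the same $t$ in the definition of $f^\up(k)$ gives $f^\up(k)+g^*(k)\ge f(t)+g(t)$. This is the second.

(3) Here $f-q=\overline f\circ\pi$, where $\overline f$ is a walk whose steps are the free steps of $f$. Both transforms equal $\overline f$.

(4) If $f\succeq p_j$, then $f-q-\pi$ is nondecreasing. Hence so are both functions $t\mapsto f(t)-q(t)\pm|k-\pi(t)|$. For every $k$, the maximum defining $f^\up$ is attained at $t=\ell$ and the minimum defining $f^\dn$ at $t=0$. So both transforms are increasing. If $f\preceq p_{j-1}$, the same two functions are nonincreasing, and both transforms are decreasing.
\end{proof}

\begin{example}\label{ex:mixed}
Take $\ell=3$ and one pivot with steps $+,-,+$. For the first strip we have $\pi_1=(0,1,1,2)$ and $q_1=(0,0,-1,-1)$. The walk $f=(0,-1,0,-1)$ is unsettled, and its transforms are $f_1^\up=(0,1,0)$ and $f_1^\dn=(0,-1,0)$. So two transforms of a single walk can be incomparable.
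\end{example}

\subsection{Sign changes of transforms}

Transforms of the same kind create no sign changes, even when we sum over all strips. This is a version of \cite[Lemma 3.5]{AJ} for many pivots. We prove it by the usual exchange argument for Monge matrices.

\begin{lemma}\label{lem:same}
For each $\circ\in\{\up,\dn,*\}$ we have $\sum_{j=1}^m\sigma(f_j^\circ,g_j^\circ)\le\sigma(f,g)$.
\end{lemma}

\begin{proof}
We have $f_j^\up=-(-f)_j^*$, and the lower transforms are the dual transforms for the chain $-p_m\prec\dots\prec-p_0$. So it suffices to treat the dual transform.

Put $e_{j,k}(t)=q_j(t)+|k-\pi_j(t)|$, so that $f_j^*(k)=\pair{e_{j,k}}f$. The walk $e_{j,k}$ lies in the $j$th strip, and it descends on exactly the first $k$ free steps. List these walks with $j$ decreasing and, for each $j$, with $k$ increasing. The list is weakly decreasing for $\preceq$.

Write $\delta(e)=\pair ef-\pair eg$. Let $r$ be the sum in the lemma, and assume $r\ge1$. The increments of $\delta$ along the list change sign at least $r$ times. So there is a subsequence of $r+2$ walks on which $\delta$ is alternately low and high. For a low walk $e$, choose $t$ minimizing $e+f$. Then $(f-g)(t)\le\delta(e)$. For a high walk $e$, choose $t$ minimizing $e+g$. Then $(f-g)(t)\ge\delta(e)$. It remains to show that the chosen points strictly increase.

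Let $e\succeq e'$ be consecutive in the subsequence, with chosen points $t$ and $t'$. By the symmetry between $f$ and $g$, assume that $e$ is low and $e'$ is high. If $t'\le t$, then $e(t')+e'(t)\le e(t)+e'(t')$, because $e-e'$ is nondecreasing. Therefore
\[
\pair eg+\pair{e'}f\le e(t')+g(t')+e'(t)+f(t)\le\pair ef+\pair{e'}g.
\]
This says that $\delta(e')\le\delta(e)$, a contradiction.
\end{proof}

Example \ref{ex:mixed} shows that transforms of different kinds can create sign changes. The next lemma limits their number in a single strip.

\begin{lemma}\label{lem:mixed}
Let $s\ge1$, and suppose that $\sigma\le s$ for every pair among $f,g,p_{j-1},p_j$. Then $\sigma(f_j^\up,g_j^\dn)\le25s$.
\end{lemma}

\begin{proof}
Cut $[0,\ell]$ into consecutive intervals $I_1,\dots,I_r$, with $r\le2s+1$, on each of which $f$ is comparable with both $p_{j-1}$ and $p_j$. Define $\varphi_i$ by the formula for $f_j^\up$ with $t$ restricted to $I_i$. Then $f_j^\up=\max_i\varphi_i$.

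If $f\succeq p_j$ or $f\preceq p_{j-1}$ on $I_i$, then one endpoint of $I_i$ attains the maximum for every $k$, as in Lemma \ref{lem:transforms}(4). So $\varphi_i$ increases and then decreases. Otherwise $p_{j-1}\preceq f\preceq p_j$ on $I_i$. In this case $\varphi_i$ increases to the left of $\pi_j(I_i)$, copies the free steps of $f$ on $\pi_j(I_i)$, and decreases to the right.

For $t\le t'$, the function $|k-\pi_j(t)|-|k-\pi_j(t')|$ is nondecreasing in $k$. It follows that $\varphi_{i'}-\varphi_i$ is nondecreasing for $i<i'$. (To compare $k<k'$, take $t$ optimal for $\varphi_i(k')$ and $t'$ optimal for $\varphi_{i'}(k)$.) Hence the largest index attaining $\max_i\varphi_i(k)$ is nondecreasing in $k$.

Treat each step at which this index changes as a block by itself. The steps of $f_j^\up$ then fall into at most $4r$ consecutive blocks, each of which is constant or copies the corresponding free steps of $f$. Negating all walks gives the same description of $g_j^\dn$ in terms of $g$.

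The common refinement has at most $8(2s+1)$ blocks. No sign change occurs within a block on which either transform has constant steps. The other blocks contain at most $\sigma(f,g)\le s$ sign changes in total. Adding one for each junction gives at most $17s+8\le25s$.
\end{proof}

\section{Records coming from walks}\label{sec:records}

We now define records and two costs for comparing them. These definitions do not refer to any graph or chain, which will allow us to compare records from different graphs. We then attach records to walks.

\begin{definition}
A {\it record} $x$ is a finite tree, defined recursively. It has a {\it header} of four integers $\alpha_0(x),\alpha_1(x),\beta_0(x),\beta_1(x)$ and one of four types.
\begin{itemize}
\item A {\it leaf} has no children and satisfies $\alpha_i(x)=\beta_i(x)$ for some $i\in\{0,1\}$.
\item A {\it cut record} has children $x_1,\dots,x_m$.
\item A {\it passive record} has children $x_0,x_1,\dots,x_m$.
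\item An {\it active record} has children $x_j^\up,x_j^\dn$ for $1\le j\le m$, and possibly a child $x_0$. If $x_0$ is absent, we require $x_j^\up=x_j^\dn$ for some $j$.
\end{itemize}
All children are records. The number $m\ge1$ is the {\it width}.
\end{definition}

\begin{definition}\label{def:costs}
The {\it moving cost} $D(x,x')$ and the {\it meeting cost} $E(x,y)$ take values in $\mathbb Z\cup\{\infty\}$. Start with
\begin{align*}
D_0(x,x')&=\max_{i\in\{0,1\}}\max\{\alpha_i(x)-\alpha_i(x'),\ \beta_i(x)-\beta_i(x')\},\\
E_0(x,y)&=\max_{i\in\{0,1\}}\max\{\beta_i(x)+\alpha_i(y),\ \alpha_i(x)+\beta_i(y)\}.
\end{align*}
If either record is a leaf, set $D=D_0$ and $E=E_0$. For two other records of equal width, use the following rules.
\begin{itemize}
\item If $x$ and $x'$ have the same type, then $D(x,x')$ is the maximum of $D_0(x,x')$ and the moving costs from the children of $x$ to the corresponding children of $x'$. The child $x_0$ is used only when both records have it.
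\item If $x$ and $y$ are cut records, then $E(x,y)=\max\{E_0(x,y),\ \min_jE(x_j,y_j)\}$.
\item If $x$ is active and $y$ is passive, then $E(x,y)=E(y,x)$ is the maximum of $E_0(x,y)$, all the $E(x_j^\dn,y_j)$, and $E(x_0,y_0)$ when $x_0$ is present.
\end{itemize}
All remaining costs are $\infty$.
\end{definition}

A plan specifies how a walk is to be taken apart.

\begin{definition}
A {\it plan of length $\ell$} is a finite tree of one of the following forms.
\begin{itemize}
\item A {\it terminal plan} has no data. It is allowed only when $\ell\le1$.
\item A {\it cut plan} consists of points $0=t_0<\dots<t_m=\ell$ and subplans of lengths $t_j-t_{j-1}$.
\item A {\it pivot plan} consists of a chain $p_0\prec\dots\prec p_m$ of length $\ell$, a subplan of length $\ell$ with index $0$, and subplans of lengths $\ell_1,\dots,\ell_m$. It also declares one of two {\it roles}, first or second, to be active. The other role is passive.
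\end{itemize}
\end{definition}

\begin{definition}
Given a plan of length $\ell$, each walk $f$ of length $\ell$ has a record $X(f)$ in the first role and a record $Y(f)$ in the second. Both have the header
\[
\alpha_0=f(0),\qquad\alpha_1=f(\ell),\qquad\beta_0=f(\ell)-\ell,\qquad\beta_1=f(0)-\ell.
\]
If $f$ is monotone, both records are leaves. This covers every walk when the plan is terminal. Otherwise the children are records in the same role, formed with the corresponding subplans.
\begin{itemize}
\item A cut plan gives a cut record. Its children come from the restrictions of $f$ to the intervals $[t_{j-1},t_j]$.
\item In the passive role, a pivot plan gives a passive record. Its children come from $f,f_1^*,\dots,f_m^*$.
\item In the active role, a pivot plan gives an active record. Its children come from the $f_j^\up$ and $f_j^\dn$. It has a child of index $0$, coming from $f$, exactly when $f$ is unsettled.
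\end{itemize}
\end{definition}

An increasing walk has $\alpha_0=\beta_0$, and a decreasing walk has $\alpha_1=\beta_1$. Together with Lemma \ref{lem:transforms}(3), this shows that $X(f)$ and $Y(f)$ are records. Our first result says that records formed with a common plan are cheap to compare.

\begin{proposition}\label{prop:complete}
For a fixed plan and all walks $f,g$ of its length,
\[
D(X(f),X(g))\le\max(f-g),\qquad D(Y(f),Y(g))\le\max(f-g),\qquad E(X(f),Y(g))\le\pair fg.
\]
\end{proposition}

\begin{proof}
The bounds on $D_0$ are immediate. For every $t$ we have $f(\ell)-\ell\le f(t)-t$ and $g(0)\le g(t)+t$, so $f(\ell)-\ell+g(0)\le\pair fg$. The other three terms of $E_0$ are symmetric to this one.

For the children we use induction on the plan. Restrictions and transforms do not increase $\max(f-g)$, which gives the bounds on $D$. For a cut plan, $\pair fg$ is the least of the pairings on the pieces. For a pivot plan, we apply the first inequality of Lemma \ref{lem:transforms}(2).
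\end{proof}

The next result rules out shortcuts. Only its two starting records need to come from the plan.

\begin{proposition}\label{prop:sound}
Fix a plan and walks $f,g$ of its length. Let $x^0,\dots,x^r$ and $y^0,\dots,y^{r'}$ be any records with $x^0=X(f)$ and $y^0=Y(g)$. Then
\begin{equation}\label{eq:sound}
\sum_{a=1}^rD(x^{a-1},x^a)+E(x^r,y^{r'})+\sum_{a=1}^{r'}D(y^{a-1},y^a)\ \ge\ \pair fg.
\end{equation}
\end{proposition}

\begin{proof}
Call the left side $C$ and assume that it is finite. We use induction on the plan.

Suppose first that one of the records is a leaf. By symmetry, say that it is $x^a$, with $\alpha_i(x^a)=\beta_i(x^a)$. Track $\alpha_i$ from $x^0$ to $x^a$, track $\beta_i$ from $x^a$ to $x^r$, and track $\alpha_i$ along the second sequence. This gives
\begin{align*}
C&\ge\bigl(\alpha_i(x^0)-\alpha_i(x^a)\bigr)+\bigl(\beta_i(x^a)-\beta_i(x^r)\bigr)+\bigl(\beta_i(x^r)+\alpha_i(y^{r'})\bigr)+\bigl(\alpha_i(y^0)-\alpha_i(y^{r'})\bigr)\\
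&=\alpha_i(x^0)+\alpha_i(y^0).
\end{align*}
The last expression is the value of $f+g$ at an endpoint, so it is at least $\pair fg$. This case includes terminal plans.

Now suppose that there are no leaves. Since $C$ is finite, every record has the same type and width as the first record of its sequence. In each case below, we select one child of each record so that no term in \eqref{eq:sound} increases. We then apply the induction hypothesis to a subplan.

For a cut plan, choose $j$ minimizing $E(x_j^r,y_j^{r'})$ and select the $j$th children throughout. Then $C$ is at least the pairing of the $j$th restrictions of $f$ and $g$, which is at least $\pair fg$.

For a pivot plan, assume by symmetry that the first role is active. If every $x^a$ has a child of index $0$, select the children of index $0$ in both sequences. They start from $f$ and $g$ themselves, so $C\ge\pair fg$.

Otherwise there are $a$ and $j$ with $(x^a)_j^\up=(x^a)_j^\dn$. From the first sequence select
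\[
(x^0)_j^\up,\ \dots,\ (x^a)_j^\up=(x^a)_j^\dn,\ \dots,\ (x^r)_j^\dn,
\]
and from the second select the $j$th children. Definition \ref{def:costs} shows that no moving cost increases. The meeting cost does not increase because the first sequence ends with a lower child. That sequence begins with an upper child, so induction and Lemma \ref{lem:transforms}(2) give $C\ge\pair{f_j^\up}{g_j^*}\ge\pair fg$.
\end{proof}

\section{Plans with short records}\label{sec:short}

The results of Section \ref{sec:records} hold for every plan. In this section, we choose a plan adapted to two given families of walks. We describe the construction in rounds, explain how to pick the pivots in one round, and then bound the total size.

Throughout the section, $\mathcal F$ and $\mathcal G$ are nonempty sets of at most $N$ walks of length $\ell$, where $1\le\ell\le N$ and $N\ge2$. We assume that $\sigma\le2$ for any two walks in the same set, and that all values have absolute value at most $2N$. The set $\mathcal F$ takes the first role and $\mathcal G$ takes the second. Put
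\[
b=\bigl\lceil2^{\sqrt{\log N}}\bigr\rceil,\qquad K=\lceil\log_b\ell\rceil,\qquad s=2\cdot25^K,\qquad R=20b^2s,\qquad B=sR^2/b.
\]
Since $K\le\sqrt{\log N}+1$, each of $b,s,R,B$ is $2^{O(\sqrt{\log N})}$.

\subsection{Cells and rounds}

We build the plan from the top in $K$ rounds. After $k$ rounds, the subplans still to be specified are called {\it cells}. Each has length at most $b^{K-k}$. Initially there is one cell, and after round $K$ we make every cell terminal.

The active role alternates from round to round. In round $k+1$, each cell becomes a pivot plan with at most $b$ pivots. Each of its subplans becomes a cut plan with as few pieces of length at most $b^{K-k-1}$ as possible. These pieces are the new cells. A single subplan has at most $b$ pieces, and the strips together have at most $2b+1\le3b$. So each cell produces at most $4b$ new cells.

\begin{definition}
Each cell has, for each role, a list of nonmonotone walks called {\it occurrences}. Every occurrence has an {\it owner} in $\mathcal F$ or $\mathcal G$, according to its role. Initially the occurrences are the nonmonotone members of these sets, and each owns itself. In a round, an occurrence $f$ sends the following walks to the subplans.
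\begin{itemize}
\item In the passive role, it sends $f,f_1^*,\dots,f_m^*$.
\item In the active role, if it is unsettled, it sends $f$ and all the $f_j^\up$ and $f_j^\dn$.
\item In the active role, if it is settled, it sends the single walk $f_j^\up=f_j^\dn$ for one strip $j$ containing it.
\end{itemize}
The nonmonotone restrictions of these walks to the new cells are the {\it successors} of $f$. They are the new occurrences, and they have the same owner as $f$.
\end{definition}

By Lemma \ref{lem:transforms}(4), the transforms omitted in the third case give leaves. An occurrence has at most $4b$, $7b$, or $b$ successors in the three cases respectively.

We always choose the pivots of a cell from among its active occurrences. By Lemmas \ref{lem:same} and \ref{lem:mixed}, two occurrences with the same role and cell satisfy $\sigma\le2\cdot25^k\le s$ after $k$ rounds. Also, an owner has at most $2^k\le s$ occurrences in any one cell.

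\begin{definition}
Fix a role and the current collection of cells. Given a probability distribution $w$ on the owners for that role, assign to each occurrence the weight of its owner. For a cell $Q$, set
\[
\omega_w(Q)=\sum_fw(f),\qquad\chi_w(Q)=\sum_{f,g}w(f)w(g)\sigma(f,g),
\]
where $f$ and $g$ run independently over the occurrences of this role in $Q$.
\begin{itemize}
\item The {\it load} $\kappa$ is the largest total number of occurrences with one owner.
\item The {\it disorder} is $\eta=R\max_w\sum_Q\sqrt{\chi_w(Q)}$.
\end{itemize}
\end{definition}

Note that $\sum_Q\omega_w(Q)\le\kappa$ for every $w$. Initially $\kappa\le1$ and $\eta\le2R$. We write $\kappa'$ and $\eta'$ for the values after one more round.

\begin{lemma}\label{lem:passive}
For any choice of pivots, the passive role satisfies $\kappa'\le4b\kappa$ and $\eta'\le3\sqrt b\,\eta$.
\end{lemma}

\begin{proof}
The first bound counts successors. By Lemma \ref{lem:same}, the values of $\chi_w$ on the cells produced by $Q$ sum to at most $2\chi_w(Q)$. Here one copy accounts for subplan $0$ and the other for all the strips. By the Cauchy--Schwarz inequality, their square roots sum to at most $\sqrt{8b\,\chi_w(Q)}$.
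\end{proof}

\subsection{Choosing pivots}

We first find pivots that work on average for a given distribution.

\begin{lemma}\label{lem:pivots}
Let $w$ be a probability distribution on the active owners and let $Q$ be a cell. Write $\omega=\omega_w(Q)$ and $\chi=\chi_w(Q)$. There is a choice of at most $b$ pivots in $Q$ for which
\begin{itemize}
\item the unsettled active occurrences have total weight at most $b\sqrt\chi/R$, and
\item the successors of the settled active occurrences have total weight at most $12(\omega+R\sqrt\chi)$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\omega=0$, use no pivots. Otherwise put $\theta=(\omega+R\sqrt\chi)/b$. For this proof only, divide each occurrence into identical copies of weight at most $\theta$. Let $c(f)$ be the total weight of the occurrences incomparable with $f$. Then $\sum_fw(f)c(f)\le\chi$.

Scan the occurrences in increasing order of their number of upward steps. Skip any that is incomparable with a pivot already chosen, and add the others to a current group. As soon as the group has weight at least $\theta$, choose a member minimizing $c$ as a pivot and begin a new group.

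Every group has weight less than $2\theta$, and there are at most $\omega/\theta\le b$ pivots. The pivots are pairwise comparable. After we identify those with the same steps and adjoin the two monotone walks, they form a chain.

If $p$ is chosen from a group, then $\theta c(p)$ is at most the sum of $w(f)c(f)$ over that group. The groups are disjoint. Hence the unsettled occurrences have weight at most
\[
\sum_pc(p)\le\chi/\theta\le b\sqrt\chi/R.
\]

A settled occurrence is never skipped. If it has a successor in strip $j$, then its number of upward steps is strictly between those of $p_{j-1}$ and $p_j$, by Lemma \ref{lem:transforms}(4). For fixed $j$, all such occurrences lie in at most two consecutive groups, so they have weight at most $4\theta$. The strips have at most $3b$ pieces in total. The successors therefore have weight at most $12b\theta$.
\end{proof}

Every vertex needs a short label, so an average bound is not enough. The minimax theorem lets us control all owners at once.

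\begin{lemma}\label{lem:active}
For the active role, put $T=26(\kappa+\eta)+B\ln(2N)$. The pivots can be chosen so that $\kappa'\le T$ and $\eta'\le4\sqrt b\,\eta+T$.
\end{lemma}

\begin{proof}
Given pivots in every cell, charge each active owner $1$ for each successor of its settled occurrences and $R^2/b$ for each of its unsettled occurrences. The charge to one owner from one cell is at most $sR^2/b=B$.

By Lemma \ref{lem:pivots}, for every $w$ there is a choice of pivots with $w$-average charge at most $12\kappa+13\eta$. There are finitely many choices. So the minimax theorem gives a random choice under which every owner has expected charge at most $12\kappa+13\eta$.

Now sample the pivots of the different cells independently, each from its marginal distribution. The expectations do not change, and the charge $C$ to an owner becomes a sum of independent variables in $[0,B]$. Since $e^z\le1+2z$ for $0\le z\le1$, we have $\mathbb E\,e^{C/B}\le e^{2\mathbb EC/B}$. Markov's inequality gives $\Pr(C>T)\le1/(2N)$. There are at most $N$ owners, so some choice charges each of them at most $T$. Fix this choice.

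An unsettled occurrence has at most $7b\le R^2/b$ successors. Hence $\kappa'\le T$. Moreover, each owner has at most $bT/R^2$ unsettled occurrences.

To bound $\eta'$, let $w$ be any distribution, and let $z(Q)$ be the weight of the unsettled active occurrences in $Q$. Then $\sum_Qz(Q)\le bT/R^2$. We claim that the cells $Q'$ produced by $Q$ satisfy
\begin{equation}\label{eq:chi}
\sum_{Q'}\chi_w(Q')\le3\chi_w(Q)+100\,bs\,z(Q)^2.
\end{equation}
Subplan $0$ contributes at most $\chi_w(Q)$. By Lemma \ref{lem:same}, pairs of upper transforms contribute at most $\chi_w(Q)$, and so do pairs of lower transforms. The walk sent by a settled occurrence is both an upper and a lower transform, so every pair involving it has now been counted. The remaining pairs consist of an upper and a lower transform of unsettled occurrences. By Lemma \ref{lem:mixed}, they contribute at most $2\cdot25s\,z(Q)^2$ in each of at most $2b$ strips. This proves \eqref{eq:chi}.

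The Cauchy--Schwarz inequality now gives
\[
\sum_{Q'}\sqrt{\chi_w(Q')}\le4\sqrt b\,\sqrt{\chi_w(Q)}+20b\sqrt s\,z(Q).
\]
Sum over $Q$ and multiply by $R$. We obtain $\eta'\le4\sqrt b\,\eta+20b^2\sqrt s\,T/R\le4\sqrt b\,\eta+T$.
\end{proof}

\subsection{The size of a record}

We encode a record by listing its type, width, header, and children in a fixed self-delimiting binary code. Whenever $x_j^\up=x_j^\dn$, we set a flag and write that child only once. Two rounds divide the bound on the length of a cell by $b^2$, while they multiply our bound on the load by only $O(b)$. This is the source of the square root below.

\begin{theorem}\label{thm:short}
There is a plan for which every record $X(f)$ with $f\in\mathcal F$, and every record $Y(g)$ with $g\in\mathcal G$, has an encoding of $\sqrt\ell\,2^{O(\sqrt{\log N})}$ bits.
\end{theorem}

\begin{proof}
Use Lemma \ref{lem:active} to choose the pivots in every round. Fix a role and put $\Phi=\kappa+\eta+B\ln(2N)$, so that $T\le26\Phi$. By Lemmas \ref{lem:passive} and \ref{lem:active}, any single round multiplies $\Phi$ by at most $200b$.

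After an active round followed by a passive round, the load is at most $4bT\le104b\Phi$. The disorder is at most $3\sqrt b\,(4\sqrt b\,\eta+T)\le90b\Phi$. So these two rounds together also multiply $\Phi$ by at most $200b$.

Any initial sequence of rounds splits into at most $K/2$ such pairs and at most two single rounds. The initial value of $\Phi$ is $2^{O(\sqrt{\log N})}$, and $b^K\le b\ell$. Therefore at every stage
\[
\kappa\le(200b)^{K/2+2}\,2^{O(\sqrt{\log N})}\le\sqrt\ell\,2^{O(\sqrt{\log N})}.
\]

A monotone walk has a record with one node. In the encoding of any other record, each node is the record of an occurrence with the given owner, or a child or grandchild of such a record. Each occurrence accounts for $O(b)$ nodes in this way. Summing over the $K$ rounds gives $\sqrt\ell\,2^{O(\sqrt{\log N})}$ nodes. A transform increases the largest absolute value of a walk by at most $2N$, so each node needs $O(\log N)$ bits.
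\end{proof}

\begin{remark}
For $\ell=0$ we use the terminal plan, and every record has $O(\log N)$ bits.
\end{remark}

\section{Planar graphs embed isometrically in a graph with $2^{n^{1/3+o(1)}}$ vertices}\label{sec:main}

We now turn records into vertices of a universal graph. We first treat bipartite graphs and then remove that hypothesis by subdividing edges.

Fix $N$ and $\tau$, and let $\mathcal H$ be any class of connected bipartite planar graphs with at most $N$ vertices. For each $H\in\mathcal H$, number its vertices and make the choices of Subsection \ref{sub:planar}. The {\it name} of a region is its least vertex number. The {\it level} of a vertex $v$ is $0$ if $v$ is marked. Otherwise it is the level of the region $\Gamma$ with $v\in P(\Gamma)$.

For each region $\Gamma$ and each pair $(\epsilon,\epsilon')\in\{L,R\}^2$, apply Theorem \ref{thm:short} to
\[
\mathcal F=\{f_v^\epsilon:v\in\Gamma\},\qquad\mathcal G=\{f_v^{\epsilon'}:v\in\Gamma\}.
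\]
This is allowed by Lemma \ref{lem:graphwalks}(4). Write $X^{\epsilon\epsilon'}$ and $Y^{\epsilon\epsilon'}$ for the records formed with the resulting plan. By Lemma \ref{lem:graphwalks}(2), both sets contain every projected walk.

\begin{definition}
Let $v$ have level $h$. Its {\it label} $\lambda(v)$ consists of the vector of distances in $H$ from $v$ to the marked vertices, in order, followed by $h$ {\it entries}. The $i$th entry concerns the region of level $i$ containing $v$. It holds the name of this region and, for each $(\epsilon,\epsilon')$, four records:
\begin{itemize}
\item the record $X^{\epsilon\epsilon'}(f_v^\epsilon)$, which {\it belongs to side} $\epsilon$;
\item the record $Y^{\epsilon\epsilon'}(f_v^{\epsilon'})$, which {\it belongs to side} $\epsilon'$; and
\item the {\it projected records} $X^{\epsilon\epsilon'}(\widetilde f_v)$ and $Y^{\epsilon\epsilon'}(\widetilde f_v)$.
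\end{itemize}
\end{definition}

Call two records {\it close} if the moving cost is at most $1$ in both directions.

\begin{definition}\label{def:host}
The vertices of the graph $U(\mathcal H)$ are all the labels that occur for members of $\mathcal H$. Two distinct labels with $h$ and $h'$ entries are adjacent if the following conditions hold.
\begin{enumerate}
\item Their vectors have the same length and differ by at most $1$ in each coordinate.
\item In each entry $i\le\min(h,h')$, the names agree and corresponding projected records are close.
\item In each entry $i<\min(h,h')$, corresponding records belonging to either side are close.
\item In entry $\min(h,h')$, if this number is positive, there is a side such that corresponding records belonging to that side are close.
\end{enumerate}
\end{definition}

A path may cross a separator many times, and the records belonging to one side cannot follow it through all these crossings. The projected records carry us from the first visit to the last.

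\begin{proposition}\label{prop:embedding}
For every $H\in\mathcal H$, the map $\lambda$ is an isometric embedding of $H$ in $U(\mathcal H)$.
\end{proposition}

\begin{proof}
Let $\lambda(u)=z_0,z_1,\dots,z_r=\lambda(v)$ be a path in $U(\mathcal H)$, where $r\ge0$. We first show that $r\ge d_H(u,v)$. Let $i$ be the least number of entries in a label on this path.

If $i=0$, then some $z_a$ is the label of a marked vertex in some member of $\mathcal H$. Its vector therefore has a zero coordinate. Let $q$ be the marked vertex of $H$ indexing that coordinate. Condition (1) gives $d_H(u,q)\le a$ and $d_H(v,q)\le r-a$, as required.

Suppose that $i\ge1$. By condition (2), the vertices $u$ and $v$ lie in the same region of level $i$. From now on we look only at $i$th entries. Let $z_a$ and $z_{a'}$ be the first and last labels on the path with exactly $i$ entries. Let $\epsilon$ be a side provided by condition (4) for the edge $z_{a-1}z_a$, and let $\epsilon'$ be one for the edge $z_{a'}z_{a'+1}$. If either edge does not exist, choose the corresponding side arbitrarily.

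We use the records indexed by $(\epsilon,\epsilon')$. Apply Lemma \ref{lem:graphwalks}(2) in the graphs from which $z_a$ and $z_{a'}$ come. In each of these labels, the side records equal the projected records in the same role. By Proposition \ref{prop:complete}, the two projected records of $z_{a'}$ have meeting cost at most $0$.

Form two sequences of records.
\begin{itemize}
\item In the first role, follow the side records from $z_0$ to $z_a$, and then the projected records from $z_a$ to $z_{a'}$.
\item In the second role, follow the side records from $z_r$ back to $z_{a'}$.
\end{itemize}
These sequences make $r$ moves in total, each of cost at most $1$, and their last records meet at cost at most $0$. They begin at $X^{\epsilon\epsilon'}(f_u^\epsilon)$ and $Y^{\epsilon\epsilon'}(f_v^{\epsilon'})$, which are formed with a common plan. Proposition \ref{prop:sound} and Lemma \ref{lem:graphwalks}(1) give
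\[
r\ge\pair{f_u^\epsilon}{f_v^{\epsilon'}}\ge d_H(u,v).
\]
The case $r=0$ shows in particular that $\lambda$ is injective.

It remains to check that each edge $uv$ of $H$ maps to an edge. Let the levels of its ends be $h\le h'$. Condition (1) is clear. The two ends lie in a common region $\Gamma$ at every level $i\le h$. If $i<h$, the edge avoids $P(\Gamma)$, so it belongs to both $\Gamma^L$ and $\Gamma^R$. If $i=h$, it belongs to at least one of them. Conditions (2)--(4) now follow from Lemma \ref{lem:graphwalks}(3) and Proposition \ref{prop:complete}.
\end{proof}

Counting the labels proves the two theorems in the introduction.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $\Delta\ge1$.
\begin{enumerate}
\item The planar graphs with at most $n$ vertices have an isometric-universal graph $U$ with
\[
\log|V(U)|\le n^{1/3}\,2^{O(\sqrt{\log n})}.
\]
Every isometric-universal graph $U$ for the $n$-vertex planar graphs has $\log|V(U)|=\Omega(n^{1/3})$.
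\item The connected planar graphs with at most $n$ vertices and diameter at most $\Delta$ have an isometric-universal graph $U$ with $\log|V(U)|\le\sqrt\Delta\,2^{O(\sqrt{\log n})}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $G$ be a connected planar graph with at most $n$ vertices. Subdividing each edge once gives a bipartite planar graph $H$ with at most $N=4n$ vertices, and it doubles all distances between the original vertices. Let $\mathcal H$ be the class of these subdivisions.

By Lemma \ref{lem:regions} and Theorem \ref{thm:short}, every label has an encoding of
\begin{equation}\label{eq:bits}
O\bigl((N/\tau)\log N\bigr)+\sqrt\tau\,2^{O(\sqrt{\log N})}
\end{equation}
bits. The first term pays for the marked vertices and the second for the $O(\log N)$ entries. Taking $\tau=\lceil N^{2/3}\rceil$ gives $\log|V(U(\mathcal H))|\le n^{1/3}2^{O(\sqrt{\log n})}$.

Obtain $U'$ from $U(\mathcal H)$ by joining all pairs of vertices at distance two. This replaces each distance $d$ by $\lceil d/2\rceil$. By Proposition \ref{prop:embedding}, the original vertices therefore give an isometric copy of $G$ in $U'$. The disjoint union of $n$ copies of $U'$ also accommodates disconnected graphs, with each component in its own copy. This proves the upper bound in (1).

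For the lower bound, number the vertices of any isometric-universal graph $U$. These numbers form distance labels of $\lceil\log|V(U)|\rceil$ bits, decoded by $d_U$. Now apply Theorem \ref{thm:lower}.

For (2), restrict $\mathcal H$ to subdivisions of graphs with diameter at most $\Delta$. All depths in such a subdivision are at most $2\Delta+1$. With $\tau=2\Delta+3$, no vertex is marked, so the first term of \eqref{eq:bits} disappears. The graph $U'$ then has the required size.
\end{proof}

We end with two conjectures. The factor $2^{O(\sqrt{\log n})}$ arises in Section \ref{sec:short}, where we balance a fixed power of $b$ against a constant loss in every round. Distance labels need only a polylogarithmic factor \cite{AJ}, and we expect the same here.

\begin{conjecture}
The $n$-vertex planar graphs have an isometric-universal graph with $2^{\widetilde O(n^{1/3})}$ vertices.
\end{conjecture}

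Apart from the linear bound on the number of edges, our construction uses planarity only in Lemmas \ref{lem:regions} and \ref{lem:graphwalks}. This suggests that the exponent persists more widely.

\begin{conjecture}
For every proper minor-closed class, the $n$-vertex members have an isometric-universal graph with at most $2^{n^{1/3+o(1)}}$ vertices.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{AJ} S.~Alstrup and M.~V.~Jensen, \emph{Near-optimal distance labeling for unweighted planar graphs}, arXiv:2612.41099.

\bibitem{Chan} T.~M.~Chan, \emph{Optimal partition trees}, Discrete Comput. Geom. \textbf{47} (2012), 661--690.

\bibitem{CW} B.~Chazelle and E.~Welzl, \emph{Quasi-optimal range searching in spaces of finite VC-dimension}, Discrete Comput. Geom. \textbf{4} (1989), 467--489.

\bibitem{DEGJMM} V.~Dujmovi\'c, L.~Esperet, C.~Gavoille, G.~Joret, P.~Micek, and P.~Morin, \emph{Adjacency labelling for planar graphs (and beyond)}, J. ACM \textbf{68} (2021), Article 42.

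\bibitem{EGG} L.~Esperet, C.~Gavoille, and C.~Groenland, \emph{Isometric universal graphs}, SIAM J. Discrete Math. \textbf{35} (2021); arXiv:2103.08570.

\bibitem{GPPR} C.~Gavoille, D.~Peleg, S.~P\'erennes, and R.~Raz, \emph{Distance labeling in graphs}, J. Algorithms \textbf{53} (2004), 85--112.

\bibitem{GU} P.~Gawrychowski and P.~Uzna\'nski, \emph{Better distance labeling for unweighted planar graphs}, Algorithmica \textbf{85} (2023), 1805--1823.

\bibitem{KNR} S.~Kannan, M.~Naor, and S.~Rudich, \emph{Implicit representation of graphs}, SIAM J. Discrete Math. \textbf{5} (1992), 596--603.

\bibitem{LP} J.~Li and M.~Parter, \emph{Planar diameter via metric compression}, Proceedings of the 51st ACM Symposium on Theory of Computing, 2019, 152--163.

\bibitem{LT} R.~J.~Lipton and R.~E.~Tarjan, \emph{A separator theorem for planar graphs}, SIAM J. Appl. Math. \textbf{36} (1979), 177--189.

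\bibitem{PDR} \emph{Planar distance and routing labels with $\widetilde O(n^{1/3})$ bits}, preprint, arXiv:2612.42316.

\bibitem{RW} N.~Rotbart and O.~Weimann, \emph{\~Optimal facial distance labeling in planar graphs}, arXiv:2611.11479.

\end{thebibliography}

\end{document}
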